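\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\K{\mathcal K}
\def\Y{\mathcal Y}
\def\H{\mathcal H}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\S{\Sigma}
\def\a{\alpha}
\def\g{\gamma}
\def\de{\delta}
\def\e{\varepsilon}
\def\l{\lambda}
\def\om{\omega}
\def\pa{\partial}
\def\be{\mathbf e}
\def\Reg{{\rm Reg}}
\def\pv{{\rm p.v.}\!}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Triple junctions for fractional perimeters]{Triple junctions in isoperimetric clusters\\ for fractional perimeters}
\author{Claude}
\date{Autonomous unpublished manuscript}

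\begin{abstract}
For every $s\in(0,1)$, the only singular minimizing cone for the fractional perimeter of planar clusters is shown to be the $120$-degree triple junction, as conjectured by Cesaroni and Novaga. In every dimension, fractional isoperimetric clusters are proved to consist of $C^{1,\a}$-hypersurfaces meeting in threes at $120$ degrees, outside a set of codimension three.
\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to prove Plateau's $120$-degree law for the fractional perimeter, in every dimension $n\ge2$ and for every order $s\in(0,1)$. An {\it $N$-cluster} $\E$ is a measurable partition of $\R^n$ into chambers $\E(0),\dots,\E(N)$. With $K(x)=|x|^{-n-s}$, its $s$-perimeter is
\[
P_s(\E)=\frac12\sum_{h=0}^N\int_{\E(h)}\int_{\E(h)^c}K(x-y)\,dy\,dx\,.
\]
The cluster is {\it isoperimetric} if it minimizes $P_s$ among the clusters with the same volume vector $m(\E)=(|\E(1)|,\dots,|\E(N)|)\in(0,\infty)^N$.

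Colombo and Maggi \cite{CM} proved that isoperimetric clusters exist for all volumes and have bounded boundary $\pa\E$. They also showed that $\pa\E$ is the union of a relatively open $C^{1,\a}$-hypersurface $\Reg(\E)$ and of a closed singular set $\S(\E)$, which has Hausdorff dimension at most $n-2$ and is discrete if $n=2$. We determine the structure of $\pa\E$ along $\S(\E)$.

A {\it $Y$-cone} is a cluster with three nonempty chambers, which are wedges of opening $2\pi/3$ with a common $(n-2)$-dimensional edge. Let $\S_Y(\E)$ be the set of points at which some tangent cone to $\E$ is a $Y$-cone, and let $\S_*(\E)=\S(\E)\setminus\S_Y(\E)$.

\begin{theorem}\label{thm main}
Let $n\ge2$, $N\ge 2$, $s\in(0,1)$, and let $\E$ be an isoperimetric $N$-cluster in $\R^n$.
\begin{enumerate}
\item[(i)] For every $\a\in(0,s)$, $\S_Y(\E)$ is an $(n-2)$-dimensional manifold of class $C^{1,\a}$. Near each of its points, $\pa\E$ is the union of three $C^{1,\a}$-hypersurfaces with boundary, which meet along their common boundary $\S_Y(\E)$ at $120$ degrees.
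\item[(ii)] $\S_*(\E)$ is compact. It is empty if $n=2$, finite if $n=3$, and of upper Minkowski dimension at most $n-3$ if $n\ge4$.
\item[(iii)] $\pa\E\setminus\S_*(\E)$ is connected, $\H^{n-1}(\pa\E)<\infty$, and $0<\H^{n-2}(\S(\E))<\infty$.
\end{enumerate}
\end{theorem}

In the plane, $\pa\E$ is thus a finite connected network of $C^{1,\a}$-arcs meeting in threes at equal angles. Statements (i), (ii) and the upper bounds in (iii) hold locally for all $(\Lambda,r_0)$-minimizing clusters, and in that class the dimension $n-3$ is optimal for every $s$; see Remark \ref{rem sharp}. We point out that \cite[Theorem 1.1]{CM} is worded with $\H^{n-2}(\S(\E))=0$ for $n\ge3$. What is proved in \cite[Theorem 3.13]{CM} is the dimension bound recalled above, and by (iii) the stronger wording fails whenever $N\ge2$.

Theorem \ref{thm main} rests on the following classification.

\begin{theorem}\label{thm cones}
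For every $s\in(0,1)$ and $N\ge2$, a conical $N$-cluster in $\R^2$ with nonempty boundary is minimizing if and only if it is a pair of complementary half-planes or a $Y$-cone.
\end{theorem}

We now compare these results with earlier work. For the classical perimeter, existence and almost everywhere regularity are due to Almgren \cite{Alm}. Regularity along triple junctions is due to Taylor \cite{Tay} in $\R^3$ and to Simon \cite{Sim93} in general. In the fractional setting, Savin and Valdinoci \cite{SV} classified the planar minimizing cones with two chambers. The closest result to ours is by Cesaroni and Novaga \cite{CN}. They showed that $\Reg(\E)$ is smooth and that a stationary cone with three sectors has equal angles. By $\Gamma$-convergence they obtained Theorem \ref{thm cones} for $s$ sufficiently close to $1$, and they conjectured it for all $s$. They also noted the lack of a regularity theory up to the singular set, and we know of no such result for any value of $s$. Gabard and Millot \cite{GM} study partial regularity for more general surface tensions.

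We do not classify the minimizing cones in $\R^3$, so the points of $\S_*(\E)$ are not described. Even with two chambers that classification is, to our knowledge, available only for $s$ near $1$ \cite{CV} or near $0$ \cite{Tsi}.

The proofs occupy three sections. In section \ref{sec cones} we classify planar cones. As in \cite{SV} we use translations which are cut off at a large scale, but we move only part of the cone, as in Steiner's classical competitor. The resulting energy change has order $t^{2-s}$, and we determine its sign from a log-convexity property of the kernel and from the subharmonicity of $K$. In section \ref{sec junction} we prove an $\e$-regularity theorem at $Y$-cones. The use of densities and of the absence of holes in the singular set is borrowed from \cite{Sim93}, and the blow-up scheme is modelled on \cite{Sim97}. The main new step is a Liouville theorem for the linearized system. Section \ref{sec global} contains the global statements.

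\section{Minimizing cones in the plane}\label{sec cones}

\subsection{Notation and known results}\label{sec notation}
We identify $\E$ with the map $u=u_\E=\sum_h1_{\E(h)}\be_h$, where $\be_0,\dots,\be_N$ is the standard basis of $\R^{N+1}$. Chambers may be empty or have infinite volume. The $s$-perimeter in a ball $B$ is
\[
P_s(\E;B)=Q_B(u):=\frac14\iint_{\R^{2n}\setminus(B^c\times B^c)}|u(x)-u(y)|^2K(x-y)\,dx\,dy\,.
\]
A cluster is {\it $(\Lambda,r_0)$-minimizing} if, for all balls $B$ of radius less than $r_0$, we have $P_s(\E;B)<\infty$ and
\[
P_s(\E;B)\le P_s(\F;B)+\Lambda\,|\{u_\E\ne u_\F\}|\qquad\text{whenever }\{u_\E\ne u_\F\}\Subset B\,.
\]
It is {\it minimizing} if $\Lambda=0$ and $r_0=\infty$. The blow-up $\E^{x,r}=(\E-x)/r$ of a $(\Lambda,r_0)$-minimizing cluster is $(\Lambda r^s,r_0/r)$-minimizing. A sequence is {\it asymptotically minimizing} if its terms are $(\Lambda_k,r_k)$-minimizing with $\Lambda_k\to0$ and $r_k\to\infty$.

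We use the following facts about $(\Lambda,r_0)$-minimizing clusters. The numbering of \cite{CM} is that of the arXiv version.

\smallskip
\noindent{\bf (F1)} \cite[Lemma 3.4]{CM} There are $\sigma_0=\sigma_0(n,s,N)>0$ and $r_1=r_1(n,s,N,\Lambda,r_0)>0$ such that, for $r<r_1$, $|\E(h)\cap B_r(x)|\le\sigma_0r^n$ implies $|\E(h)\cap B_{r/2}(x)|=0$. We always replace each chamber by its closed measure-theoretic support. Then $\pa\E$ is the Lebesgue-null set of the points lying in at least two chambers.

\smallskip
\noindent{\bf (F2)} An asymptotically minimizing sequence subconverges to a minimizing cluster, in $L^1_{\rm loc}$ and, chamber by chamber, locally in the Hausdorff sense. Limits of $\E^{x,r_k}$ with $r_k\to0$ are cones, called tangent cones.

\smallskip
\noindent{\bf (F3)} \cite[Theorem 3.10]{CM} There is a quantity $\Phi_\E(x,r)=\Phi_{\E^{x,r}}(0,1)$ such that $\Phi_\E(x,r)+C\Lambda r^s$ is nondecreasing on $(0,r_0)$. For a minimizing cluster, it is constant in $r$ exactly when $\E$ is a cone with vertex $x$. It is continuous along the convergent sequences in (F2).

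\smallskip
\noindent The compactness and continuity statements are obtained in the proof of \cite[Theorem 3.7]{CM}, following \cite[Theorem 3.3, Proposition 9.1]{CRS}; only almost-minimality is used there. As usual, it follows that the density $\Theta_\E(x)=\Phi_\E(x,0^+)$ is jointly upper semicontinuous in $x$ and $\E$, and that a minimizing cone $\K$ with $\Theta_\K(x)\ge\Theta_\K(0)$ is invariant in the direction $x$.

\smallskip
\noindent{\bf (F4)} \cite[proof of Theorem 3.3]{CM}, \cite{CG} For every $\eta>0$ there is $\e>0$ with the following property. Suppose that $\E$ is $(1,2)$-minimizing, that only $\E(i)$ and $\E(j)$ meet $B_1$, and that in $B_1$ they lie in $\{x_n\le\e\}$ and $\{x_n\ge-\e\}$ respectively. Then in $\{|x'|<1/2,\,|x_n|<1/2\}$ they are separated by a $C^1$-graph with slope at most $\eta$.

\smallskip
\noindent{\bf (F5)} \cite[Proposition 3.11, Theorem 3.12, Proposition 3.14]{CM} $\K\times\R$ is minimizing if and only if $\K$ is. The tangent cones to a minimizing cone at $x\ne0$ are invariant in the direction $x$. For $n=2$ the singular set is discrete. Moreover, by Almgren's stratification (see \cite{Whi}), for $n\ge3$ the points at which no tangent cone is invariant in $n-2$ independent directions form a set of Hausdorff dimension at most $n-3$.

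\smallskip
\noindent{\bf (F6)} \cite[Theorem 2.11, Propositions 2.6 and 3.2]{CM} Isoperimetric clusters exist, have bounded boundary, and are $(\Lambda,r_0)$-minimizing for some $\Lambda$ and $r_0$. If $\E$ is isoperimetric and $\F$ is close enough to $\E$ in $L^1$, then $P_s(\E)\le(1+C|m(\F)-m(\E)|)P_s(\F)$.

\smallskip
We also need the Euler--Lagrange inequality. The proof below is Cabr\'e's foliation argument \cite{Cab}.

\begin{lemma}\label{lem EL}
Let $\E$ be $(\Lambda,r_0)$-minimizing. Suppose that in a vertical cylinder $U$ only $\E(i)$ and $\E(j)$ appear, lying below and above the graph of a continuous function $f$. Let $\varphi\in C^2$ touch $f$ from below at $x_0\in U$. Set $\chi(y)=\sgn(\varphi(y')-y_n)$ in $U$ and $\chi=1_{\E(i)}-1_{\E(j)}$ outside $U$. Then
\[
\pv\int\chi(y)K(x_0-y)\,dy\le\Lambda\,.
\]
\end{lemma}

\begin{proof}
Suppose not. After a small quadratic perturbation of $\varphi$, the contact is strict. Put $\l(x)=x_n-\varphi(x')$ and $A=\{x\in U:x_n>f(x'),\ \l(x)<t\}$. This set has positive measure and shrinks to $x_0$ as $t\to0^+$. Transferring $A$ to $\E(i)$ lowers the energy by
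\[
\int_A\int\big(1_{\E(i)}-1_{\E(j)\setminus A}\big)(y)\,K(x-y)\,dy\,dx\,.
\]
Truncate $K$ to $\{|x-y|>\de\}$. By antisymmetry, we may then add $1_A(y)\sgn(\l(x)-\l(y))$ to the bracket without changing the integral. For $y\in U$ the new bracket is at least $\sgn(\l(x)-\l(y))$. Letting $\de\to0$, the gain is at least $\int_Ah$, where
\[
h(x)=\pv\int_U\sgn(\l(x)-\l(y))K(x-y)\,dy+\int_{U^c}\chi(y)K(x-y)\,dy\,.
\]
Since $h$ is continuous and $h(x_0)>\Lambda$, the gain exceeds $\Lambda|A|$ for small $t$, a contradiction.
\end{proof}

\subsection{A splitting inequality}
In the rest of this section $n=2$, we identify $\R^2$ with $\mathbb C$, and $u$ is a minimizing cone with nonempty boundary. By (F5), $u$ is a step function of the polar angle $\theta$ with $q\ge2$ jumps. The jump rays divide the plane into $q$ {\it sectors}. Adjacent sectors have different labels, but a label may a priori be repeated.

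\begin{lemma}\label{lem split}
Let $\Gamma$ be a closed sector of opening less than $\pi$, and let $v\in\Gamma\setminus\{0\}$. Suppose that $u=u^++u^-$, where $u^\pm$ are step functions of $\theta$, $u^+=0$ outside $\Gamma$, and no jump ray of $u^-$ lies in $\Gamma$, except possibly $\R_+v$. Set $V(x)=\int(u^-(y)-u^-(x))K(x-y)\,dy$. Then
\[
\Psi(v):=\int_\Gamma u^+(x)\cdot\big[V(x+v)-V(x)-\pa_vV(x)\big]\,dx\le0\,.
\]
\end{lemma}

\begin{proof}
Subtract from $u^-$ a multiple of the indicator of a half-plane bounded by $\R v$, so as to remove the jump along $\R_+v$. This gives $V=V_0+V_1$, where $\pa_vV_0=0$, $|V_0|\le C\dist(\cdot,\R v)^{-s}$, and $V_1$ is $(-s)$-homogeneous and smooth near $\Gamma\setminus\{0\}$. Also $|x+tv|\ge c(|x|+t)$ for $x\in\Gamma$ and $t\ge0$. So the integral converges, and $\Psi(tv)=t^{2-s}\Psi(v)$.

For $\eta\in C_c^\infty(\R^2)$ set
\[
\Xi_t(x)=x+t\eta(x)v\,,\qquad u_t^+=u^+\circ\Xi_t^{-1}\,,\qquad u_t=u^-+u_t^+\,.
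\]
We consider two cases:
\begin{enumerate}
\item[(a)] $\eta\ge0$, $\eta=1$ near $0$, and $t>0$ is small;
\item[(b)] $\eta=0$ near $0$, and $|t|$ is small.
\end{enumerate}
In both cases $u_t$ is a cluster. Indeed, a line parallel to $v$ which misses the origin meets $\Gamma$ in a half-line or not at all, and $u^-$ is constant on a neighborhood of that half-line in the line. Along such a line, passing from $u$ to $u_t$ only moves the jump points of $u^+$ inside this neighborhood.

If $B$ is a ball containing the support of $\eta$, then
\[
Q_B(u_t)-Q_B(u)=Q_B(u_t^+)-Q_B(u^+)-\int_\Gamma u^+\cdot\big[(1+t\pa_v\eta)\,V\circ\Xi_t-V\big]\,.
\]
A change of variables shows that $Q_B(u_t^+)$ is smooth in $t$, and that its derivative at $0$ is linear in $\eta$. The last integral equals
\[
t\int_\Gamma u^+\cdot\pa_v(\eta V)+\int_\Gamma u^+\cdot\big[V\circ\Xi_t-V-t\eta\,\pa_vV\big]+O(t^2)\,.
\]
Outside a neighborhood of the origin, both the middle integral and the integral defining $\Psi(tv)$ contribute $O(t^2)$. Hence, by minimality,
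\[
0\le Q_B(u_t)-Q_B(u)=t\,D(\eta)-\eta(0)\,|t|^{2-s}\Psi(v)+O(t^2)\,,
\]
where $D$ is linear and, by scaling, $D(\eta(\cdot/2))=2^{1-s}D(\eta)$. In case (b) both signs of $t$ are allowed, so $D(\eta)=0$. If $\eta$ is as in (a), then $\eta-\eta(\cdot/2)$ is as in (b). Therefore $D(\eta)=0$ in this case too, and $\Psi(v)\le0$.
\end{proof}

We now compute $\Psi$ for translations along an edge. Let $0<\om<\pi$, $S_\om=\{0<\theta<\om\}$ and $\tau=e^{i\om}$. Let $g$ be a real step function of $\theta\in(0,2\pi)$ which vanishes on $(0,\om')$ for some $\om'>\om$. Set $W_g=K*g$ and
\[
I_\om[g]=\int_0^\infty\big[W_g(e_1+r\tau)-W_g(r\tau)\big]\,dr\,.
\]
Replacing $e_1$ by $te_1$ multiplies this integral by $t^{1-s}$. Write the points of $S_\om$ as $r\tau+te_1$ and integrate in $t$ first. This gives
\begin{equation}\label{edge}
\begin{split}
&\int_{S_\om}\big[W_g(x+e_1)-W_g(x)-\pa_1W_g(x)\big]dx\\
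&\qquad=\sin\om\int_0^\infty\!\!\int_0^1\big[W_g(r\tau)-W_g(r\tau+te_1)\big]dt\,dr=-\frac{\sin\om}{2-s}\,I_\om[g]\,.
\end{split}
\end{equation}
Differentiating the scaling relation at $t=1$ gives $(1-s)I_\om[g]=\int_0^\infty\pa_1W_g(e_1+r\tau)\,dr$. The measure $\pa_1g$ has density $-[g](\theta)\sin\theta$ on the ray of angle $\theta$, where $[g](\theta)=g(\theta^+)-g(\theta^-)$. Thus
\begin{equation}\label{jumps}
\begin{split}
(1-s)I_\om[g]&=-\sum_{\om<\theta<2\pi}[g](\theta)\,Z_\om(\theta)\,,\\
Z_\om(\theta)&:=\sin\theta\int_0^\infty\!\!\int_0^\infty K(e_1+r\tau-te^{i\theta})\,dr\,dt\,.
\end{split}
\end{equation}
Note that $Z_\om(\theta)$ has the sign of $\sin\theta$.

\subsection{A lower bound on the angles}
Set $\mu=1+s/2$ and
\[
J(\theta)=\int_0^\infty\frac{t\,dt}{(1+t^2-2t\cos\theta)^{\mu}}\,,\qquad0<\theta<2\pi\,.
\]
Then $J(2\pi-\theta)=J(\theta)$, $J$ is strictly decreasing on $(0,\pi]$, and $J(\theta)$ is comparable to $\theta^{-1-s}$ near $0$. For $g$ as above and $0<\vartheta\le\om$,
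\begin{equation}\label{polar}
W_g(re^{i\vartheta})=r^{-s}\int_\om^{2\pi}g(\theta)J(\theta-\vartheta)\,d\theta\,.
\end{equation}

\begin{lemma}\label{lem logconvex}
$\log J$ is convex on $(0,2\pi)$.
\end{lemma}

\begin{proof}
The function $h=(1+t^2-2t\cos\theta)^{-\mu}$ satisfies
\[
t^2h_{tt}+(2\mu+1)th_t+h_{\theta\theta}+2\mu\cot\theta\,h_\theta=0\,.
\]
Multiplying by $t$ and integrating by parts, we get $J''+(2+s)\cot\theta\,J'=2sJ$. So $p=J'/J$, which is positive on $(\pi,2\pi)$, solves
\[
p'=2s-p^2-(2+s)\,p\cot\theta\,.
\]
Letting $\theta\to\pi$ gives $p'(\pi)=2s/(3+s)>0$. At a first zero of $p'$ in $(\pi,2\pi)$ we would have $p''=(2+s)p/\sin^2\theta>0$, which is impossible. Hence $p'>0$ on $[\pi,2\pi)$, and by symmetry on $(0,2\pi)$.
\end{proof}

\begin{lemma}\label{lem angle}
Every sector of $u$ has opening greater than $\pi/3$. In particular, $q\le5$.
\end{lemma}

\begin{proof}
Suppose that the smallest sector is $S_\om$, with $\om\le\pi/3$. Let $h$ be its label, and let $p$ be the label of the sector across the ray $\theta=\om$.

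\smallskip
\noindent{\it Step one: two necessary conditions.} Apply Lemma \ref{lem split} with $\Gamma=\overline{S_\om}$, $v=e_1$ and $u^+=(\be_h-\be_p)1_{S_\om}$. On $S_\om$ we have $(\be_h-\be_p)\cdot V=W_g$, where
\[
g=0\ \text{ on }(0,\om)\,,\qquad g=1+1_{\{u=\be_h\}}-1_{\{u=\be_p\}}\ \text{ on }(\om,2\pi)\,.
\]
By \eqref{edge}, $I_\om[g]\ge0$. Next, Lemma \ref{lem EL}, applied from both sides, gives the stationarity condition
\begin{equation}\label{stationary}
\pv\int\big(1_{\{u=\be_h\}}-1_{\{u=\be_p\}}\big)(y)\,K(\tau-y)\,dy=0\,.
\end{equation}
Subtracting the same identity for the two half-planes bounded by $\R\tau$, we find
\begin{equation}\label{mass}
\int_\om^{2\pi}g(\theta)J(\theta-\om)\,d\theta=2\int_{\pi+\om}^{2\pi}J(\theta-\om)\,d\theta\,.
\end{equation}
Finally, $0\le g\le2$. Since $S_\om$ is the smallest sector, $g\le1$ on $(2\pi-\om,2\pi)$.

\smallskip
\noindent{\it Step two: an extremal profile.} Define $\theta_0\in(\om,\pi+\om)$ by
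\[
2\int_{\theta_0-\om}^\pi J=\int_\om^{2\om}J\,.
\]
As $J$ decreases on $(0,\pi]$ and $2\om\le\pi-\om/2$, we have $\theta_0<\pi+\om/2$. The function
\[
g^*=2\cdot1_{(\theta_0,2\pi-\om)}+1_{(2\pi-\om,2\pi)}
\]
satisfies \eqref{mass}. Moreover $g\ge g^*$ on $(\om,\theta_0)$ and $g\le g^*$ on $(\theta_0,2\pi)$. For $0<\vartheta<\om$, the ratio $\varrho(\theta)=J(\theta-\vartheta)/J(\theta-\om)$ is nondecreasing on $(\om,2\pi)$ by Lemma \ref{lem logconvex}. Hence
\[
\int_\om^{2\pi}(g-g^*)J(\theta-\vartheta)\,d\theta=\int_\om^{2\pi}(g-g^*)\big(\varrho(\theta)-\varrho(\theta_0)\big)J(\theta-\om)\,d\theta\le0\,.
\]
By \eqref{polar}, $W_g\le W_{g^*}$ in $S_\om$, with equality on $\R_+\tau$. Therefore
\begin{equation}\label{tocontradict}
0\le(1-s)I_\om[g]\le(1-s)I_\om[g^*]=-2Z_\om(\theta_0)+Z_\om(2\pi-\om)\,.
\end{equation}

\smallskip
\noindent{\it Step three: the right-hand side is negative.} This is clear if $\theta_0\le\pi$. Otherwise write $\theta_0=\pi+\psi_0$ with $0<\psi_0<\om/2$. Let $F(\psi)=\int_0^\psi J(\pi-\theta)\,d\theta$, so that $F'$ is strictly increasing on $[0,\pi)$. For $\psi\in(0,\pi)\setminus\{\om\}$, use polar coordinates in the sector spanned by $\tau$ and $e^{i\psi}$ to get
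\[
-Z_\om(\pi+\psi)=\sin\psi\;\frac{F(\om)-F(\psi)}{\sin(\om-\psi)}\,.
\]
The function $(\om-\psi)\sin\psi/\sin(\om-\psi)$ is increasing on $(0,\om)$, because its logarithmic derivative is
\[
\frac{\sin\om}{\sin\psi\,\sin(\om-\psi)}-\frac1{\om-\psi}>0\,.
\]
Its value at $\om/2$ is $\om/2$. Hence $-2Z_\om(\theta_0)\le\om F'(\om)$. On the other hand,
\[
-Z_\om(2\pi-\om)=\frac{F(\pi-\om)-F(\om)}{2\cos\om}>\frac{\pi-2\om}{2\cos\om}\,F'(\om)\ge\om F'(\om)\,.
\]
The last inequality holds because $\om(1+\cos\om)$ increases on $[0,\pi/3]$ and equals $\pi/2$ at $\pi/3$. This contradicts \eqref{tocontradict}.
\end{proof}

\subsection{Classification}

\begin{proposition}\label{prop cones}
A minimizing cone in $\R^2$ with nonempty boundary is a pair of half-planes or a $Y$-cone.
\end{proposition}

\begin{proof}
{\it Step one: no label is repeated.} Otherwise $q\in\{4,5\}$, and there are three consecutive sectors with labels $p,h,p$. Let $S$ be the middle one, and let $S'$ be the open sector formed by all three. By Lemma \ref{lem angle}, the opening of $S$ is less than $\pi$ and that of $S'$ is greater than $\pi$. Put $\l=2-s>1$. Choose a closed sector $\Gamma$ with $S\subset\Gamma\subset S'\cup\{0\}$ and with opening in $(\pi/\l,\pi)$.

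Let $u^+=(\be_h-\be_p)1_S$ and $g=(\be_h-\be_p)\cdot(u^--\be_p)$. Then $g\ge0$, $g=0$ in $S'$, and $g\not\equiv0$. With $W=K*g$, Lemma \ref{lem split} gives
\[
\Psi(v)=\int_S\big[W(x+v)-W(x)-v\cdot\nabla W(x)\big]dx\le0\qquad\forall v\in\Gamma\,.
\]
Since $\Delta K>0$ away from the origin, $\Delta\Psi(v)=\int_S\Delta W(x+v)\,dx>0$. Write $\Psi=r^\l\psi(\theta)$, so that $\psi''+\l^2\psi>0$. On an interval $[\theta_1,\theta_2]$ of directions in $\Gamma$ with length $\pi/\l$, we obtain
\[
0<\int_{\theta_1}^{\theta_2}(\psi''+\l^2\psi)\sin\big(\l(\theta-\theta_1)\big)\,d\theta=\l\big(\psi(\theta_1)+\psi(\theta_2)\big)\le0\,,
\]
a contradiction.

\smallskip
\noindent{\it Step two: the angles are equal.} As the labels are distinct, \eqref{stationary} on the ray between two sectors of openings $\om_1$ and $\om_2$ reads $\int_{\om_1}^{\om_2}J=0$. So all openings are equal to $2\om$, where $\om=\pi/q$.

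\smallskip
\noindent{\it Step three: $q\le3$.} Suppose $q\ge4$. Let $\{|\theta|<\om\}$ be a sector, with label $h$, and let $p$ and $p'$ be the labels of its upper and lower neighbors. Apply Lemma \ref{lem split} with $\Gamma=\{|\theta|\le\om\}$, $v=e_1$ and
\[
u^+=(\be_h-\be_p)1_{\{0<\theta<\om\}}+(\be_h-\be_{p'})1_{\{-\om<\theta<0\}}\,.
\]
The two halves of $\Gamma$ contribute equally to $\Psi$. For the upper half, $(\be_h-\be_p)\cdot(u^--\be_p)=1_{(3\om,2\pi)}$. By \eqref{edge} and \eqref{jumps},
\[
\Psi(e_1)=\frac{2\sin\om}{(2-s)(1-s)}\,Z_\om(3\om)\,.
\]
This is positive because $3\om<\pi$, a contradiction.
\end{proof}

The minimality of $Y$-cones is proved at the end of section \ref{sec global} and is not used before then. By Proposition \ref{prop cones}, (F4) and (F5), every $(\Lambda,r_0)$-minimizing cluster satisfies
\begin{equation}\label{dim}
\S_*(\E)=\emptyset\ \text{ if }n=2\,,\qquad\dim_\H\S_*(\E)\le n-3\ \text{ if }n\ge3\,.
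\end{equation}

\section{Regularity along triple junctions}\label{sec junction}
Fix $\a\in(0,s)$, and write points of $\R^n$ as $(\xi,y)\in\R^2\times\R^{n-2}$. For $a\in\Z/3\Z$ let $\tau_a=e^{2\pi ia/3}$ and $\nu_a=i\tau_a$, and let $Y(a)\subset\R^2$ be the closed sector between $\tau_a$ and $\tau_{a+1}$.

Let $\mathcal O$ be the set of linear maps $\Pi:\R^n\to\R^2$ with $\Pi\Pi^T={\rm Id}$. For $\Pi\in\mathcal O$, let $\Y_\Pi$ be the $Y$-cone with chambers $\Pi^{-1}(Y(a))$, $a=0,1,2$. Its {\it spine} is $\ker\Pi$. We set $\Pi_0(\xi,y)=\xi$ and $\Y=\Y_{\Pi_0}$, and we denote by $\Theta_Y$ the constant value of $\Phi_\Y(0,r)$. Finally, let
\[
Q_\rho=\{(\xi,y):|y|<\rho,\ \xi\cdot\tau_a<\rho\ \ \forall a\}\,.
\]

\begin{theorem}\label{thm eps}
There is $\rho>0$ with the following property. Let $\E_k$ be an asymptotically minimizing sequence converging to $\Y$. Then, for $k$ large, there are $C^{1,\a}$-functions
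\[
\zeta:\{|y|<\rho\}\to\R^2\,,\qquad f_a:\{(t,y):|y|<\rho,\ \zeta(y)\cdot\tau_a\le t<\rho\}\to\R\,,
\]
with Lipschitz constants at most $1/10$, such that inside $Q_\rho$
\[
\S(\E_k)=\S_Y(\E_k)=\{(\zeta(y),y)\}\,,\qquad\E_k(a-1)\cap\E_k(a)=\{(t\tau_a+f_a(t,y)\nu_a,y)\}\,.
\]
No other chamber meets $Q_\rho$, and the three graphs meet along the graph of $\zeta$ at $120$ degrees.
\end{theorem}

\subsection{Flatness at all scales}
We say that $\E$ is {\it within $d$ of} $\F$ in a set $A$ if, for every $h$, each point of $\E(h)\cap A$ has distance at most $d$ from $\F(h)$. In particular, $\E(h)\cap A=\emptyset$ when $\F(h)$ is empty. Let $T(\E)=\E(0)\cap\E(1)\cap\E(2)\subset\S(\E)$ be the set of {\it triple points}. For $z\in T(\E)$ set
\[
\beta_\E(z,r)=\inf\big\{\e:\E\text{ is within }\e r\text{ of }z+\Y_\Pi\text{ in }B_r(z)\text{ for some }\Pi\in\mathcal O\big\}\,.
\]
When this is finite, $\Pi_{z,r}$ denotes an optimal $\Pi$. We make two elementary observations.

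\smallskip
{\it Rigidity.} If $z\in T(\E)$ and $\E$ is within $d$ of both $z+\Y_\Pi$ and $z'+\Y_{\Pi'}$ in $B_r(z)$, then
\begin{equation}\label{rigid}
|\Pi'(z-z')|+r\,|\Pi-\Pi'|\le Cd\,.
\end{equation}
Indeed, $\Pi'(z-z')$ is within $d$ of all three sectors, which bounds the first term. So we may assume $z=z'=0$ and $0<d\le cr$. If $x\in B_{r/2}$ and $\Pi x=t\tau_a$ with $t>r/4$, the points $x\pm2d\,\Pi^T\nu_a$ lie in $\E(a)$ and $\E(a-1)$. Hence $|\Pi'x\cdot\nu_a|\le Cd$. The unit vector $\Pi'^T\nu_a$ is thus within $Cd/r$ of $\pm\Pi^T\nu_a$, and the position of the chambers forces the plus sign.

\smallskip
{\it No holes.} Suppose that $\E$ is within $\eta r$ of $z+\Y_\Pi$ in $B_r(z)$, with $\eta>0$ small, and let $x\in B_{r/2}(z)$ lie on the spine $z+\ker\Pi$. In the $2$-plane through $x$ orthogonal to the spine, take the triangle whose vertices lie on the three bisectors at distance $3\eta r$ from $x$. Each chamber misses the side opposite to its vertex. By the Knaster--Kuratowski--Mazurkiewicz lemma, {\it the triangle contains a triple point}. By \eqref{dim}, almost none of these planes meets $\S_*(\E)$. Consequently
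\begin{equation}\label{noholes}
\dist(x,\S_Y(\E))\le4\eta r\,.
\end{equation}

\begin{lemma}\label{lem flat}
Let $\E_k$ be as in Theorem \ref{thm eps}. For $k$ large we have $\S(\E_k)\cap B_2\subset T(\E_k)$, and
\[
\sup\{\beta_{\E_k}(z,r):z\in T(\E_k)\cap B_2,\ 0<r\le1\}\to0\,.
\]
\end{lemma}

\begin{proof}
{\it Step one.} We prove the convergence with $Z_k=\S_Y(\E_k)\cap B_3$ in place of $T(\E_k)\cap B_2$. By (F2), for $k$ large $Z_k$ consists of triple points, and $\beta_{\E_k}(z,r)\to0$ uniformly for $z\in Z_k$ and $r\in[\de,1]$, for each $\de>0$. If the claim fails, there are then a small $\eta>0$, points $z_k\in Z_k$ and radii $r_k\to0$ such that, along a subsequence,
\[
\beta_{\E_k}(z_k,r_k)>\eta\ge\beta_{\E_k}(z_k,2r_k)\,.
\]
Let $\F$ be a limit of $\F_k=\E_k^{z_k,r_k}$. We have $\Theta_{\E_k}(z_k)=\Theta_Y$. Also $\Phi_{\E_k}(z_k,1)\to\Theta_Y$, because $z_k$ approaches the spine of $\Y$. By (F3), $\Phi_\F(0,\cdot)\equiv\Theta_Y$, so $\F$ is a cone.

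By \eqref{noholes}, $\S_Y(\F_k)$ contains $n-2$ points within $8\eta$ of an orthogonal family of vectors of length $1/2$. Their limits are linearly independent and have density at least $\Theta_Y$. Hence $\F$ is invariant in $n-2$ directions. Since $0\in T(\F)$, (F5) and Proposition \ref{prop cones} show that $\F$ is a $Y$-cone. Then $\beta_{\F_k}(0,1)\to0$, a contradiction.

\smallskip
\noindent{\it Step two.} Let $x\in\S(\E_k)\cap B_2$ and $d=\dist(x,\S_Y(\E_k))$. By (F4) and \eqref{noholes}, $d\to0$ uniformly in $x$. Suppose $d>0$, and take $z\in Z_k$ with $|x-z|<2d$. By step one, $\beta_{\E_k}(z,8d)$ is arbitrarily small for $k$ large. By \eqref{noholes}, $x$ has distance at least $d/2$ from $z+\ker\Pi_{z,8d}$. Then (F4) shows that $x$ is regular, which is false.

So $\S(\E_k)\cap B_2\subset\overline{Z_k}$. The lemma follows, since $T(\E_k)$ is closed and $\beta_{\E_k}(\cdot,r)$ is lower semicontinuous.
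\end{proof}

\subsection{Linearization}
Let $H=(0,\infty)\times\R^{n-2}$. For $x=(t,y)$ and $\bar x=(\bar t,\bar y)$ in $\R^{n-1}$ put
\[
K_0=|x-\bar x|^{-n-s}\,,\qquad K_1=\big(t^2+t\bar t+\bar t^2+|y-\bar y|^2\big)^{-(n+s)/2}\,.
\]
On $H\times H$, these are the values of $K$ between points on the same sheet and on different sheets of $\pa\Y$, and $K_1<K_0$. The linearized system is
\begin{equation}\label{jacobi}
2\,\pv\int_H\big(\phi_a(x)-\phi_a(\bar x)\big)K_0\,d\bar x+\int_H\big(\phi_a(x)+\phi_{a+1}(\bar x)+\phi_{a-1}(\bar x)\big)K_1\,d\bar x=0\,.
\end{equation}
We consider $(\Lambda,2)$-minimizing clusters $\E$ such that
\begin{equation}\label{growth}
\E\text{ is within }\e R^{1+\a}\text{ of }\Y\text{ in }B_R\text{ for }1\le R\le R_0\,,\qquad\Lambda+R_0^{-s}\le\e\,.
\end{equation}

We use the nonlocal Cordes--Nirenberg estimate of Caffarelli and Silvestre, that is, the main theorem of \cite[Section 5]{CS} with the fractional Laplacian as reference operator. In $\R^{n-1}$, let $\mathcal M^\pm_\eta f$ be the supremum and the infimum of
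\[
\int\big(f(x+z)+f(x-z)-2f(x)\big)\,b(z)\,|z|^{-n-s}\,dz
\]
over $|b-1|\le\eta$. These operators have order $1+s$. There is $\eta=\eta(n,s,\a)>0$ with the following property. If $f$ is bounded, and continuous in $\overline{B_1}$, with $\mathcal M^+_\eta f\ge-C_0$ and $\mathcal M^-_\eta f\le C_0$ in $B_1$ in the viscosity sense, then $\|f\|_{C^{1,\a}(B_{1/2})}\le C(\|f\|_\infty+C_0)$.

\begin{lemma}\label{lem linear}
{\rm(i)} Let $A\subset H$ be compact and convex. There are $\e_1,\rho,C>0$ such that, if \eqref{growth} holds with $\e\le\e_1$, then
\[
\pa\E\cap\{(t\tau_a+\l\nu_a,y):(t,y)\in A,\ |\l|<\rho\}
\]
is a graph $\l=f_a(t,y)$ with $\|f_a\|_{C^{1,\a}(A)}\le C\e$.

{\rm(ii)} Suppose that $\E_k$ satisfies \eqref{growth} with parameters $C\e_k,\Lambda_k,R_k$, where $\e_k\to0$ and $\Lambda_k+R_k^{-s}=o(\e_k)$. Then, up to a subsequence, the functions $f_{k,a}/\e_k$ converge locally uniformly in $H$ to a smooth solution of \eqref{jacobi} with $|\phi_a(x)|\le C(1+|x|)^{1+\a}$.
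\end{lemma}

\begin{proof}
Use coordinates $X=(x,\l)$ with $x=(t,y)$, adapted to the $a$-th sheet. Let $D\Subset H$ be a ball whose radius $2\rho$ is small compared with its distance from $\pa H$. Let $D'$ be the concentric ball of radius $\rho$, and let $U=D\times(-\rho,\rho)$. By (F4), for $\e$ small $\pa\E\cap U$ is a $C^1$-graph with arbitrarily small slope and with $|f_a|\le C\e$. Extend $f_a$ by zero outside $D$, and call the extension $f$. Put
\[
\chi=1_{\E(a-1)}-1_{\E(a)}\,,\qquad\chi_Y=1_{\Y(a-1)}-1_{\Y(a)}\,,\qquad\chi_0=-\sgn\l\,.
\]
Then $\chi=\sgn(f(x)-\l)+1_{U^c}(\chi-\chi_Y)+(\chi_Y-\chi_0)$. Convolving with $K$ at $X=(x,f(x))$, $x\in D'$, gives three terms $I_0,I_1,I_2$. By Lemma \ref{lem EL}, $|I_0+I_1+I_2|\le\Lambda$ in the viscosity sense.

With $G(p)=\int_0^p(1+r^2)^{-(n+s)/2}dr$, integration in the vertical variable gives
\[
I_0=\int_{\R^{n-1}}\Big[G\Big(\frac{f(x+z)-f(x)}{|z|}\Big)-G\Big(\frac{f(x)-f(x-z)}{|z|}\Big)\Big]\frac{dz}{|z|^{n-1+s}}\,.
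\]
These difference quotients are uniformly small, and they remain so when $f$ is replaced by a test function in a small neighborhood of the contact point. Hence $I_0$ lies between the values of $\mathcal M_\eta^-$ and $\mathcal M^+_\eta$, with $\eta\to0$ as $\e\to0$.

By \eqref{growth}, $|\{\chi\ne\chi_Y\}\cap B_R|\le C\e R^{n+\a}$ for $1\le R\le R_0$. As $\a<s$, the region outside a large ball $B_R$ contributes at most $C\e R^{\a-s}+CR_0^{-s}$ to $I_1$. In particular $|I_1|\le C\e$.

The function $\chi_Y-\chi_0$ is odd in $\l$ and vanishes near $\overline U$. So $I_2$ is the value at $X$ of a smooth function which is odd in $\l$. The measure $\pa_\l(\chi_Y-\chi_0)$ has density $2$ on $\{t<0,\ \l=0\}$ and density $-1/2$ on each of the two other sheets. Therefore
\[
I_2=f(x)\Big(2\int_{\R^{n-1}\setminus H}K_0\,d\bar x-\int_HK_1\,d\bar x\Big)+O(\e^2)\,.
\]
Thus $\mathcal M_\eta^+f\ge-C\e$ and $\mathcal M_\eta^-f\le C\e$ in $D'$. Statement (i) follows from the Cordes--Nirenberg estimate and a covering of $A$.

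For (ii), a subsequence converges by (i). The measures $(\chi_k-\chi_Y)/\e_k$ converge weakly to the measure with density $2\phi_a$ on the $a$-th sheet and $-\phi_b$ on the sheets $b\ne a$. No mass is lost along the spine, because the mass in $B_R\cap\{|\xi|<\de\}$ is at most $C_R\de$. Together with the tail bound, this gives
\[
\frac{I_1}{\e_k}\to2\int_{H\setminus D}\phi_a(\bar x)K_0\,d\bar x-\int_H(\phi_{a+1}+\phi_{a-1})(\bar x)K_1\,d\bar x
\]
uniformly in $D'$. Since $\eta\to0$, the stability of viscosity solutions yields
\[
2\,\pv\int_{\R^{n-1}}\big((\phi_a1_D)(\bar x)-\phi_a(x)\big)K_0\,d\bar x=-\lim_k\frac{I_1+I_2}{\e_k}\qquad\text{in }D'\,.
\]
The right-hand side has the form $c_1\phi_a+c_2$ with $c_1,c_2$ smooth. So $\phi_a$ is smooth, by interior regularity for the fractional Laplacian. Rearranging the terms gives \eqref{jacobi}.
\end{proof}

\subsection{A Liouville theorem}
The system decouples. If $(\phi_a)$ solves \eqref{jacobi}, then $w=\phi_a-\frac13\sum_b\phi_b$ solves $\A_1w=0$ and $w=\sum_b\phi_b$ solves $\A_2w=0$, where
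\begin{align*}
\A_1w(x)&=\pv\int_H\big(w(x)-w(\bar x)\big)(2K_0+K_1)\,d\bar x\,,\\
\A_2w(x)&=\pv\int_H\big(w(x)-w(\bar x)\big)(2K_0-2K_1)\,d\bar x+3w(x)\int_HK_1\,d\bar x\,.
\end{align*}
Both kernels are positive, so both operators obey the maximum principle. Let $H_r(y)=H\cap B_r((0,y))$. In the interior of $H$, the operators $\A_j$ differ from a multiple of the fractional Laplacian by a smooth potential and a smoothing term. Interior estimates and scaling therefore give
\begin{equation}\label{interior}
t^l|D^lw(t,y)|\le C_l\sup_{R\ge t}\Big(\frac tR\Big)^{1+\a}\sup_{H_{2R}(y)}|w|\qquad\text{if }\A_jw=0\,.
\end{equation}

On functions of $t$ alone, $\A_j=c\,t^{-1-s}L_j$ with $c>0$ and
\[
L_jf(t)=\pv\int_0^\infty\big(f(t)-f(\l t)\big)k_j(\l)\,d\l+b_jf(t)\,.
\]
Here, with $\mu=1+s/2$ and $k_*(\l)=(1+\l+\l^2)^{-\mu}$,
\[
k_1=2|1-\l|^{-2\mu}+k_*\,,\qquad k_2=2|1-\l|^{-2\mu}-2k_*\,,\qquad b_1=0\,,\qquad b_2=3\int_0^\infty k_*\,.
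\]
For $-1<{\rm Re}\,\g<1+s$ we have $L_jt^\g=M_j(\g)t^\g$, with $M_j$ holomorphic.

\begin{lemma}\label{lem symbol}
The zeros of $M_1$ are $0$ and $s$, those of $M_2$ are $1$ and $s-1$, and all are simple. Moreover $M_1<0$ on $(s,1+s)$, and $|M_j(\g)|\to\infty$ as $|{\rm Im}\,\g|\to\infty$, locally uniformly in ${\rm Re}\,\g$.
\end{lemma}

\begin{proof}
Since $k_j(1/\l)=\l^{2\mu}k_j(\l)$,
\[
M_j(\g)=b_j+\int_0^1(1-\l^\g)(1-\l^{s-\g})\,k_j(\l)\,d\l\,.
\]
Factor $k_*=(1-\l e^{2\pi i/3})^{-\mu}(1-\l e^{-2\pi i/3})^{-\mu}$. This shows that the Taylor coefficients of $k_*$ are bounded in modulus by those of $(1-\l)^{-2\mu}$. So $k_j=\sum_lc_{j,l}\l^l$ on $(0,1)$, with $c_{j,l}\ge0$. With $z=(\g-s/2)^2$ we obtain
\[
M_j(\g)=b_j+\sum_{l\ge0}c_{j,l}\Big[\frac{2(l+\mu)}{(l+\mu)^2-s^2/4}-\frac{2(l+\mu)}{(l+\mu)^2-z}\Big]\,.
\]
This expression is not real when $z$ is not real, and it has negative derivative for real $z<\mu^2$. So it vanishes for at most one value of $z$. Clearly $M_1(0)=0$, while
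\[
M_2(1)=2\,\pv\int_0^\infty\frac{1-\l}{|1-\l|^{2+s}}\,d\l+\int_0^\infty(1+2\l)k_*\,d\l=-\frac2s+\frac2s=0\,.
\]
This determines the zeros and the sign of $M_1$. Finally, for $\g=\g_1+i\g_2$,
\[
{\rm Re}\,M_j(\g)-M_j(\g_1)=\int_0^\infty\l^{\g_1}\big(1-\cos(\g_2\log\l)\big)k_j\,d\l\,.
\]
This tends to $\infty$ with $|\g_2|$, because $k_j$ is not integrable near $1$.
\end{proof}

Let $\mathcal L$ be the space of infinitesimal rigid motions $\ell(\xi,y)=b+Ay+c\,i\xi$, where $b\in\R^2$, $A\in\R^{2\times(n-2)}$ and $c\in\R$. We write
\[
\ell_a(t,y)=\ell(t\tau_a,y)\cdot\nu_a=(b+Ay)\cdot\nu_a+ct\,.
\]

\begin{proposition}\label{prop liouville}
Let $(\phi_a)$ be a smooth solution of \eqref{jacobi}. Suppose that for all $y\in\R^{n-2}$ and $r>0$ there is $\ell\in\mathcal L$ with
\begin{equation}\label{campanato}
|\phi_a-\ell_a|\le Cr\max\{r,1\}^\a\qquad\text{on }H_r(y)\,,\quad\forall a\,.
\end{equation}
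Then $\phi_a=\ell_a$ for all $a$, for a single $\ell\in\mathcal L$.
\end{proposition}

\begin{proof}
Let $w$ be one of the decoupled functions, with $\A_jw=0$. Let $\mathcal P_1$ be the space of affine functions of $y$, and let $\mathcal P_2=\R t$. These are annihilated by $\A_1$ and $\A_2$ respectively. It is enough to prove that $w\in\mathcal P_j$.

\smallskip
\noindent{\it Step one: bounds.} By \eqref{campanato}, there are $p_{y,r}\in\mathcal P_j$ with $|w-p_{y,r}|\le Cr\max\{r,1\}^\a$ on $H_r(y)$. Comparing consecutive dyadic radii gives
\begin{equation}\label{large}
|w-p_{y,r}|\le CR^{1+\a}\quad\text{on }H_R(y)\,,\qquad1\le r\le R\,.
\end{equation}
For $r\le1$ and $|y-y_0|\le2$, it also gives $|\nabla p_{y,r}-\nabla p_{y_0,1}|\le C(1+|\log r|)$. Fix $\kappa\in(s,1)$. It follows that $w$ extends continuously to $\overline H$, with $w=0$ on $\pa H$ if $j=2$. Moreover, $\tilde w=w-p_{y_0,1}$ satisfies
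\begin{equation}\label{small}
|\tilde w(x)-\tilde w(0,y)|\le C|x-(0,y)|^\kappa\qquad\text{for }x\in H_1(y),\ |y-y_0|\le2\,,
\end{equation}
with $C$ independent of $y_0$.

\smallskip
\noindent{\it Step two: $w$ is affine in $y$.} Let $n\ge3$ and $|h|\le1$, and set
\[
W(t,y)=w(t,y+h)-2w(t,y)+w(t,y-h)\,.
\]
Then $\A_jW=0$, and $W$ is unchanged if we subtract an element of $\mathcal P_j$ from $w$. By \eqref{large} and \eqref{interior}, $|W|\le C(1+t)^{\a-1}$. Also, $W$ satisfies \eqref{small} uniformly in $y$. So the translates of $W$ in $y$ are precompact in $C^0_{\rm loc}(\overline H)\cap C^2_{\rm loc}(H)$.

Suppose that $S=\sup W>0$. Replacing $W$ by a limit of translates, we may assume that $W(t_0,0)=S$ for some $t_0\ge0$. At an interior maximum point we would have $\A_jW>0$, because $W\to0$ as $t\to\infty$. So $W<S$ in $H$ and $t_0=0$, which forces $j=1$.

Fix $\g\in(s,\kappa)$ and consider the barrier $\mathsf b(t,y)=t^\g\chi(t)-g(y)$. Here $\chi$ is a smooth cutoff, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. The function $g\ge0$ is smooth, with $g(0)=0$ and $g=1$ for $|y|\ge1$. The kernel of $\A_1$ is even in $\bar y-y$, so $\A_1g$ is bounded. By Lemma \ref{lem symbol} there is $\de>0$ such that
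\[
\A_1\mathsf b=c\,M_1(\g)\,t^{\g-1-s}+O(1)<0\qquad\text{for }0<t<\de\,.
\]
The set $\{\mathsf b>0\}$ is bounded, so $S-W\ge c_0\mathsf b$ on $\{t\ge\de\}\cup\pa H$ for some $c_0>0$. The function $S-W-c_0\mathsf b$ cannot have a negative minimum in $\{0<t<\de\}$, since $\A_1$ of it is positive there. Hence $S-W(t,0)\ge c_0t^\g$ for small $t$. This contradicts the bound $S-W(t,0)\le Ct^\kappa$.

So $W\le0$, and likewise $W\ge0$. Therefore $w=f_0(t)+\sum_{i\ge1}f_i(t)y_i$; for $n=2$ this is trivial.

\smallskip
\noindent{\it Step three: one variable.} By \eqref{large} we have $f_i=O(t^\a)$ at infinity for $i\ge1$. These $f_i$ are differences of translates of $w$, so $L_jf_i=0$. Since $\A_j(f_iy_i)=y_i\A_jf_i=0$, also $L_jf_0=0$.

Let $f=f_i-f_i(0)$ for some $i\ge0$, and recall that $f_i(0)=0$ if $j=2$. Then $L_jf=0$. By \eqref{large}, \eqref{small} and \eqref{interior},
\[
|(t\pa_t)^lf|\le C_l(t^\kappa+t^{1+\a})\qquad\forall l\,.
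\]
Let $\mathcal X_\g$ be the space of functions with $|(t\pa_t)^lf|\le C_lt^\g$ for all $l$. For $-1<\g<1+s$, $L_j$ maps $\mathcal X_\g$ into itself. Split $f=f^0+f^\infty$ by a smooth cutoff, with $f^0=0$ for $t\ge2$ and $f^\infty=0$ for $t\le1$. Then $\psi=L_jf^0=-L_jf^\infty$ belongs to $\mathcal X_\g$ for $\g=0$ and for all $\g\in[1+\a,1+s)$.

So the Mellin transform $\hat\psi(\g)=\int_0^\infty t^{-\g-1}\psi\,dt$ is holomorphic in $0<{\rm Re}\,\g<1+s$, and it decays rapidly on vertical lines. It equals $M_j\widehat{f^0}$ for ${\rm Re}\,\g<\kappa$, and $-M_j\widehat{f^\infty}$ for ${\rm Re}\,\g>1+\a$. Choose $\g_1\in(s,\kappa)$ and $\g_2\in(1+\a,1+s)$. Mellin inversion gives
\[
f(t)=\frac1{2\pi i}\Big(\int_{{\rm Re}\,\g=\g_1}-\int_{{\rm Re}\,\g=\g_2}\Big)\frac{\hat\psi(\g)}{M_j(\g)}\,t^\g\,d\g\,.
\]
By Lemma \ref{lem symbol} and the residue theorem, $f=0$ if $j=1$, and $f\in\R t$ if $j=2$. In the second case, the growth bound gives $f_i=0$ for $i\ge1$. Thus $w\in\mathcal P_j$.
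\end{proof}

\subsection{Decay of flatness}

\begin{proposition}\label{prop decay}
There is $\e_0>0$ with the following property. If $\E$ is $(1,2)$-minimizing and $\beta_\E(z,r)\le\e_0$ for all $z\in T(\E)\cap B_1$ and $r\le1$, then
\[
\beta_\E(z,r)\le\Big(\frac r{1-|z|}\Big)^\a\qquad\forall z\in T(\E)\cap B_1\,,\ 0<r\le1-|z|\,.
\]
\end{proposition}

\begin{proof}
{\it Step one: choice of a scale.} Suppose that the conclusion fails for clusters $\E_k$ with $\e_0=1/k$. Then there are $\de_k>0$ such that
\[
A_k=\sup_{z\in T(\E_k)\cap B_1,\ r\le1-|z|}\beta_{\E_k}(z,r)\,\max\Big\{\frac r{1-|z|},\de_k\Big\}^{-\a}\in(1,\infty)\,.
\]
Choose $(\bar z_k,r_k)$ realizing at least half of this supremum. Set
\[
\e_k=\beta_{\E_k}(\bar z_k,r_k)\,,\qquad t_k=\max\Big\{\frac{r_k}{1-|\bar z_k|},\de_k\Big\}\,,\qquad R_k=\frac{1-|\bar z_k|}{2r_k}\,.
\]
Then $t_k^\a\le A_kt_k^\a\le2\e_k\to0$, so that $t_k^s=o(\e_k)$. The clusters $\F_k=\E_k^{\bar z_k,r_k}$ are $(r_k^s,2)$-minimizing, with $r_k^s+R_k^{-s}=o(\e_k)$. They satisfy $\beta_{\F_k}(0,1)=\e_k$ and
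\begin{equation}\label{allscales}
\beta_{\F_k}(z,r)\le4\e_k\max\{r,1\}^\a\qquad\forall z\in T(\F_k)\cap B_{R_k}\,,\ r\le R_k\,.
\end{equation}
Rotate so that $\Pi_{0,1}=\Pi_0$. By \eqref{rigid} and dyadic summation, $|\Pi_{0,R}-\Pi_0|\le C\e_kR^\a$ for $1\le R\le R_k$. So Lemma \ref{lem linear}(ii) applies, and yields a solution $(\phi_a)$ of \eqref{jacobi}.

\smallskip
\noindent{\it Step two: the limit is a rigid motion.} Fix $y_0\in\R^{n-2}$ and $r>0$. Since there are no holes, we find triple points $z_k=(\xi_k,y_0)$ of $\F_k$ with $\xi_k=O(\e_k)$. We take $z_k=0$ if $y_0=0$. By \eqref{rigid}, $\Pi_{z_k,r}-\Pi_0=O(\e_k)$. Along a subsequence, we therefore have
\begin{equation}\label{expansion}
\Pi_{z_k,r}(X-z_k)=\Pi_0X-\e_k\,\ell^{y_0,r}(X)+o(\e_k)
\end{equation}
locally uniformly in $X$, with $\ell^{y_0,r}$ affine. Linearizing $\Pi\Pi^T={\rm Id}$ shows that $\ell^{y_0,r}\in\mathcal L$.

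A point $X\in\F_k(a-1)\cap\F_k(a)\cap B_r(z_k)$ satisfies $|\Pi_{z_k,r}(X-z_k)\cdot\nu_a|\le r\beta_{\F_k}(z_k,r)$. Apply this to $X=(t\tau_a+f_{k,a}\nu_a,y)$. By \eqref{allscales} and \eqref{expansion},
\begin{equation}\label{limitflat}
|\phi_a-\ell_a^{y_0,r}|\le4r\max\{r,1\}^\a\qquad\text{on }H_r(y_0)\,.
\end{equation}
Proposition \ref{prop liouville} gives $\phi_a=\ell_a$ for some $\ell\in\mathcal L$. Since $\ell^{0,r}(0)=0$ for all $r$, we have $\ell(0)=0$.

\smallskip
\noindent{\it Step three: contradiction.} Choose $\Pi_k'\in\mathcal O$ with $\Pi_k'=\Pi_0-\e_k\ell+O(\e_k^2)$, and let $\de\in(0,1)$. In $B_1\cap\{|\xi|\ge\de/4\}$ the graphs converge uniformly, so there $\F_k$ is within $o(\e_k)$ of $\Y_{\Pi_k'}$.

The rest of $B_1$ is covered by finitely many balls $B_{\de/2}((0,y_0))$. On each of them $|\ell-\ell^{y_0,\de}|\le C\de$, by \eqref{limitflat} and the equivalence of norms on $\mathcal L$. By \eqref{allscales} and \eqref{expansion}, $\F_k$ is within $C\de\e_k+o(\e_k)$ of $\Y_{\Pi_k'}$ in these balls. Hence $\e_k=\beta_{\F_k}(0,1)\le C\de\e_k+o(\e_k)$, which is impossible for small $\de$.
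\end{proof}

\begin{proof}[Proof of Theorem \ref{thm eps}]
Let $k$ be large, and write $\E=\E_k$ and $T=T(\E)$. By Lemma \ref{lem flat} and Proposition \ref{prop decay}, $\S(\E)\cap B_1=T\cap B_1$, and $\beta_\E(z,r)\le Cr^\a$ for $z\in T\cap B_{1/2}$ and $r\le1/2$. By \eqref{rigid}, $\Pi_{z,r}$ converges as $r\to0$ to some $\Pi_z$, with $|\Pi_{z,r}-\Pi_z|\le Cr^\a$. Thus
\begin{equation}\label{tangent}
\E\text{ is within }Cr^{1+\a}\text{ of }z+\Y_{\Pi_z}\text{ in }B_r(z)\,,\qquad r\le1/2\,,
\end{equation}
and in particular $z\in\S_Y(\E)$. Another application of \eqref{rigid} gives, for $z,z'\in T\cap B_{1/8}$,
\begin{equation}\label{whitney}
|\Pi_z-\Pi_{z'}|\le C|z-z'|^\a\,,\qquad|\Pi_z(z'-z)|\le C|z-z'|^{1+\a}\,.
\end{equation}
For each fixed $r$, $\Pi_{z,r}\to\Pi_0$ uniformly in $z$ as $k\to\infty$. Hence $\Pi_z\to\Pi_0$ uniformly as well.

Let $\rho$ be small. Since there are no holes, every slice $\R^2\times\{y\}$ with $|y|<\rho$ contains a triple point $(\zeta(y),y)$ with $|\zeta(y)|=o(1)$. By \eqref{whitney} it is the only triple point of the slice in $Q_\rho$. Again by \eqref{whitney}, $\zeta$ is of class $C^{1,\a}$ with small gradient, and its graph has tangent space $\ker\Pi_z$.

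Let $z=(\zeta(y),y)$ and $0<d\le4\rho$. By \eqref{tangent}, a rotation of $\E^{z,d}$ satisfies \eqref{growth} with $\e=Cd^\a$ and $R_0=1/(2d)$. By Lemma \ref{lem linear}(i), in
\[
\{X\in B_{2d}(z):|\Pi_z(X-z)|\ge d/2\}
\]
the set $\pa\E$ consists of three graphs over the sheets of $z+\Y_{\Pi_z}$. The unit normal to the $a$-th graph differs from $\Pi_z^T\nu_a$ by at most $Cd^\a$, and its $C^\a$-seminorm is at most $C$.

Letting $y$ and $d$ vary, we see that $\E(a-1)\cap\E(a)$ is a graph with small slope over the domain in the statement, and that its normal extends to $T$ as $\Pi_z^T\nu_a$. It remains to check that this normal is of class $C^\a$ up to $T$. Take two points of the graph, at distances $d\ge d'$ from the triple points $z,z'$ of their slices. If their mutual distance is at most $d/4$, we use the seminorm bound. Otherwise, the normals differ by at most $C(d^\a+|z-z'|^\a)$ by \eqref{whitney}, which is again the required bound.
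\end{proof}

\section{Size of the singular set and connectedness}\label{sec global}

\subsection{A covering estimate}
Let $\E$ be $(\Lambda,r_0)$-minimizing. We call a ball {\it good} if it lies in a connected open set $U$ such that:
\begin{itemize}
\item $U\cap\S_*(\E)=\emptyset$, and $U\cap\pa\E$ is connected or empty;
\item $U\cap\pa\E$ is contained in three $1$-Lipschitz graphs of dimension $n-1$;
\item $U\cap\S(\E)$ is contained in one $1$-Lipschitz graph of dimension $n-2$.
\end{itemize}
Let $\B_t(\E)$ be the set of those $x$ such that $B_t(x)$ is not good. It increases with $t$ and contains $\S_*(\E)$. By (F4) and Theorem \ref{thm eps}, every point outside $\S_*(\E)$ is the center of a good ball. In particular, $\S_*(\E)$ is closed.

\begin{lemma}\label{lem stable}
Let $\E_k\to\E$ be asymptotically minimizing, and let $x_k\to x\notin\S_*(\E)$ and $t_k\to0$. Then $x_k\notin\B_{t_k}(\E_k)$ for $k$ large.
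\end{lemma}

\begin{proof}
By a diagonal argument, there are $\l_k\to0$ such that $|x_k-x|+t_k=o(\l_k)$ and such that $\E_k^{x,\l_k}$ converges to a single chamber, a pair of half-spaces, or a $Y$-cone. Apply (F2), (F4) or Theorem \ref{thm eps}, respectively.
\end{proof}

The next proposition is a soft form of quantitative stratification \cite{ChN}; compare \cite{CSp} for classical clusters.

\begin{proposition}\label{prop cover}
Let $\E$ be $(\Lambda,r_0)$-minimizing, $d>n-3$ and $R>0$. For all small $t$, the set $\B_t(\E)\cap B_R$ can be covered by $Ct^{-d}$ balls of radius $t$. Moreover,
\[
\H^{n-1}(\pa\E\cap B_R)+\H^{n-2}(\S(\E)\cap B_R)<\infty\,,
\]
and $\S_*(\E)$ is discrete if $n=3$.
\end{proposition}

\begin{proof}
If $n=2$, then $\S_*(\E)=\emptyset$, and by compactness $\B_t(\E)\cap B_R=\emptyset$ for small $t$. All the statements follow in this case, so let $n\ge3$.

\smallskip
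\noindent{\it Step one.} We claim that there is $\de>0$ such that, for every $(\de,1/\de)$-minimizing $\F$, the set $\B_\de(\F)\cap\overline{B_1}$ is covered by finitely many balls with radii $r_i\ge\de$ and $\sum r_i^d\le1/2$. Otherwise, take counterexamples $\F_k\to\F$ with $\de_k\to0$. By \eqref{dim}, the compact set $\S_*(\F)\cap\overline{B_1}$ is covered by finitely many open balls with $\sum r_i^d\le1/2$. By Lemma \ref{lem stable}, these balls cover $\B_{\de_k}(\F_k)\cap\overline{B_1}$ for $k$ large, a contradiction.

\smallskip
\noindent{\it Step two.} Cover $B_R$ by finitely many balls of radius $r_*$, so small that $\E^{x,r}$ is $(\de,1/\de)$-minimizing for $r\le r_*$. Let $t<r_*$. Whenever a ball of the cover has radius $r\ge t/\de$, replace it by the balls given by step one at scale $r$. Since $\B_t(\E)\subset\B_{\de r}(\E)$, we still have a cover of $\B_t(\E)\cap B_R$, and the sum of the $d$-th powers of the radii does not increase. The process ends with all radii in $[t,t/\de)$. This proves the first statement.

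\smallskip
\noindent{\it Step three.} Take $d<n-2$. The set $(\B_{2t}(\E)\setminus\B_t(\E))\cap B_R$ is covered by $Ct^{-d}$ good balls of radius $t$. So it carries at most $Ct^{n-2-d}$ of the $\H^{n-2}$-measure of $\S(\E)$, and at most $Ct^{n-1-d}$ of the $\H^{n-1}$-measure of $\pa\E$. Sum over dyadic $t$, and use $\bigcap_t\B_t(\E)=\S_*(\E)$ together with \eqref{dim}. This proves the second statement.

Finally, let $n=3$, and suppose that points $x_k\in\S_*(\E)\setminus\{x\}$ converge to $x$. Up to a subsequence, $\E^{x,|x_k-x|}$ converges to a cone $\K$ and $(x_k-x)/|x_k-x|\to e$. By (F5) and Proposition \ref{prop cones}, $e\notin\S_*(\K)$. This contradicts Lemma \ref{lem stable}.
\end{proof}

\subsection{Connectedness}
The mechanism of the next proof is that of Earnshaw's theorem in electrostatics: since $K$ is strictly subharmonic, two separate pieces cannot be in stable equilibrium.

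\begin{proposition}\label{prop connected}
If $\E$ is isoperimetric, then $\pa\E\setminus\S_*(\E)$ is connected.
\end{proposition}

\begin{proof}
Let $X=\R^n\setminus\S_*(\E)$. The removed set is closed and $\H^{n-2}$-null, so generic translates of Lipschitz curves and discs avoid it. Hence $X$ is connected and simply connected. Suppose that $\pa\E\cap X=\Gamma_1\cup\Gamma_2$, with $\Gamma_1,\Gamma_2$ nonempty, disjoint and closed in $X$.

\smallskip
\noindent{\it Step one: splitting the cluster.} Add to $\Gamma_j$ all the components of $\R^n\setminus\pa\E$ whose boundary meets $\Gamma_j$. The resulting two sets cover $X$, and they are open because every point of $X$ is the center of a good ball. So they intersect. This means that some component $\Omega$, say with label $p$, has boundary points on both $\Gamma_1$ and $\Gamma_2$.

Let $d_j=\dist(\cdot,\Gamma_j)$. The map equal to $\exp(2\pi i\,d_1/(d_1+d_2))$ on $\Omega$ and to $1$ on $X\setminus\Omega$ is continuous on $X$. It lifts to a continuous $f:X\to\R$, which equals $d_1/(d_1+d_2)$ on $\Omega$ and is integer-valued elsewhere. Set
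\[
A^+=\{f\le0\}\setminus\E(p)\,,\qquad A^-=\{f\ge1\}\setminus\E(p)\,.
\]
These are disjoint nonempty open sets, whose union is $X\setminus\E(p)$. Since $\pa\E$ is bounded, one of them is bounded. Their roles below are symmetric, so assume that $A^+$ is bounded.

If $U$ is as in the definition of a good ball, then $U\setminus\Omega$ is connected or empty. So no good ball meets both $A^+$ and $A^-$. Let
\[
A_t^\pm=\{x\in A^\pm:\dist(x,A^\mp)\ge2t\}\,.
\]
Then $A^\pm\setminus A_t^\pm\subset\B_{3t}(\E)$. Fix $\eta\in(0,1-s)$. Proposition \ref{prop cover} and a dyadic summation give
\begin{equation}\label{errors}
|A^\pm\setminus A_t^\pm|\le Ct^{3-\eta}\,,\qquad\int_{A^\pm\setminus A_t^\pm}\dist(x,A^\mp)^{-s}\,dx\le Ct^{3-s-\eta}=o(t^2)\,.
\end{equation}

\smallskip
\noindent{\it Step two: translating one piece.} Let $u^\pm=(u-\be_p)1_{A^\pm}$. For $x\in A^+$ and $y\in A^-$ set $g(x,y)=u^+(x)\cdot u^-(y)\in\{1,2\}$. For a label map $w$ we write $P_s(w)=\frac12\iint1_{\{w(x)\ne w(y)\}}K(x-y)$. Then
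\[
P_s(u)=P_s(\be_p+u^+)+P_s(\be_p+u^-)-\iint_{A^+\times A^-}g(x,y)K(x-y)\,,
\]
and all the terms are finite by \eqref{errors}.

For $|v|=t$ put $a=\be_p+u^+(\cdot-v)$ and $b=\be_p+u^-$. Let $w_v=a$ on $A^++v$ and $w_v=b$ elsewhere. For all $x,y$ we have
\[
1_{\{w_v(x)\ne w_v(y)\}}\le1_{\{a(x)\ne a(y)\}}+1_{\{b(x)\ne b(y)\}}\,.
\]
If $x\in A_t^++v$ and $y\in A_t^-$, the two sides differ by exactly $g(x-v,y)$. Using \eqref{errors}, we get
\[
P_s(w_v)-P_s(u)\le-\iint_{A_t^+\times A_t^-}g(x,y)\big[K(x-y+v)-K(x-y)\big]+o(t^2)\,.
\]
We have $\Delta K(z)=(n+s)(s+2)|z|^{-n-s-2}$. So the mean of the bracket over $|v|=t$ is at least $c\,t^2|x-y|^{-n-s-2}$. Thus, for every small $t$, some $v$ satisfies $P_s(w_v)\le P_s(u)-c\,t^2$.

On the other hand, $w_v\to u$ in $L^1$ as $t\to0$, and the volumes of $w_v$ differ from $m(\E)$ by at most $C|(A^++v)\cap A^-|=o(t^2)$. This contradicts (F6).
\end{proof}

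\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm main}]
For (i), apply Theorem \ref{thm eps} to a sequence of blow-ups converging to a $Y$-cone. Since $\pa\E$ is bounded, (ii) and the upper bounds in (iii) follow from \eqref{dim} and Proposition \ref{prop cover}. Connectedness is Proposition \ref{prop connected}.

Suppose that $\S_Y(\E)=\emptyset$. Then $\Reg(\E)$ is connected, so it separates the same two chambers at all its points. But there are at least three chambers, and each of them has boundary points in the connected set $\R^n\setminus\S_*(\E)$. So $\S_Y(\E)\ne\emptyset$, and $\H^{n-2}(\S(\E))>0$ by (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm cones}]
Necessity is Proposition \ref{prop cones}. Half-planes minimize the fractional perimeter of sets \cite{CRS}. By Theorem \ref{thm main} with $n=N=2$, a $Y$-cone occurs as a tangent cone to an isoperimetric cluster, so it is minimizing among clusters with three chambers. Additional chambers in a competitor do not help, because merging them into one of the original chambers does not increase the energy.
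\end{proof}

\begin{remark}\label{rem sharp}
For every $s\in(0,1)$ and $n\ge3$ there is a minimizing cone $\K$ in $\R^n$ with $\dim_\H\S_*(\K)=n-3$.

To see this, let $\mathcal T$ be a bounded polyhedral $3$-cluster in $\R^3$ whose four chambers coincide in $B_2$ with the cones over the faces of a regular tetrahedron. By the direct method, there is a cluster $\E$ minimizing $P_s(\E)+\Lambda|\{u_\E\ne u_{\mathcal T}\}|$. It is $(\Lambda,\infty)$-minimizing, and $|\{u_\E\ne u_{\mathcal T}\}|\le P_s(\mathcal T)/\Lambda$.

The proof of (F1) in \cite{CM} only uses competitors which transfer $\E(h)\cap B_r(x)$ to another chamber. If $B_r(x)$ misses $\mathcal T(h)$, such a transfer does not increase the penalty, so (F1) holds in that ball as if $\Lambda=0$. Hence, for $\Lambda$ large, each $\E(h)\cap B_1$ lies in a small neighborhood of $\mathcal T(h)$. The Knaster--Kuratowski--Mazurkiewicz lemma on the dual tetrahedron then gives a point common to all four chambers. A tangent cone $\K'$ at this point has four chambers, and we take $\K=\K'\times\R^{n-3}$.
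\end{remark}

\end{document}
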